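# Topological mirror symmetry for character stacks of all semisimple groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that generic character stacks of Langlands dual semisimple groups have equal stringy E-polynomials, for every Dynkin type, isogeny class, genus and number of punctures. This Betti form of the Hausel–Thaddeus conjecture was known only in type A. We also prove the corresponding identity for the singular character stacks of closed surfaces. Both results follow from an exact duality between two-dimensional field theories attached to $G(\mathbb F_q)$ and $G^\vee(\mathbb F_q)$. The proof follows Turaev's description of semisimple theories with symmetry by stabilisers and 2-cocycles.

## 1. Introduction

### 1.1. The problem and previous results

Hausel and Thaddeus [HT] predicted that moduli spaces attached to a surface and to Langlands dual groups $G,G^\vee$ have equal stringy E-polynomials. The version for character varieties, *Betti topological mirror symmetry*, is [Ha, Conjecture 3.3] for $\mathrm{SL}_n$ and $\mathrm{PGL}_n$. De Amorin [dA] conjectures it, with a motivic refinement, for arbitrary groups and punctured surfaces. The best previous results are as follows.

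* Hausel [Ha] reports a proof for closed surfaces in coprime degree when $n$ is prime or $n=4$. In that setting one can also combine the endoscopic isomorphisms of Maulik and Shen [MS] with $P=W$ for $\mathrm{SL}_n$, which has now been announced in every rank [OA].
* De Amorin and Mereb [AM] prove it for all quotients of $\mathrm{SL}_n$, with one generic regular semisimple puncture.
* For general $G$, Giannini, Kamgarpour, Nam and Whitbread [GKNW] compute the ordinary E-polynomial, assuming connected centre and strongly regular generic monodromy. Su [Su] proves $P=W$ for generic monodromy. These results do not identify the invariants of $G$ with those of $G^\vee$.
* Duality for all $G$ is known for the torus quotients $T^{2r}/W$, by work of Thaddeus; see [FGZ].

Higgs moduli spaces have different E-polynomials. Their mirror symmetry is proved in [GWZ] for $\mathrm{SL}_n/\mathrm{PGL}_n$, and in [WWW] for certain parabolic systems of types B and C.

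### 1.2. Results

Let $G$ be a connected semisimple complex group, with Borel subgroup $B$, maximal torus $T\subset B$, roots $\Phi$ and Weyl group $W$. Fix $g,n\ge0$, standard parabolic subgroups $P_i=L_iU_i$, and elements $S_i\in Z(L_i)$ for $1\le i\le n$. Put

$$\mathcal R_G(S)=\Big\{(a_j,b_j;\,c_i,x_iP_i)\in G^{2g}\times\prod_i(G\times G/P_i):\ x_i^{-1}c_ix_i\in S_iU_i,\ \ \prod_j[a_j,b_j]\prod_ic_i=1\Big\}$$

and $\mathcal M_G(S)=[\mathcal R_G(S)/G]$. If $C_G(S_i)=L_i$ for all $i$, the flags are determined by the $c_i$. Then $\mathcal M_G(S)$ is the usual character stack with $c_i$ conjugate to $S_i$. For $G^\vee$ we always use the dual parabolic subgroups $P_i^\vee=L_i^\vee U_i^\vee$.

Let $I_G(S)$ be the set of pairs $(s,r)$ with $s\in G$ semisimple and $r\in\mathcal R_G(S)$ fixed by $s$. Define

$$\operatorname{age}(s,r)=(g-1)\big(\dim G-\dim C_G(s)\big)+\sum_i\big(\dim U_i-\dim C_{U_i}(x_i^{-1}sx_i)\big).$$

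Let $I_a\subset I_G(S)$ be the constructible subset of age $a$, and set

$$E_{\rm st}(\mathcal M_G(S))=\frac1{E(G)}\sum_a(uv)^aE(I_a),$$

where $E(-)\in\mathbb Z[u,v]$ is the compactly supported Hodge–Euler polynomial.

As in [GKNW], call $S$ *generic* if $\prod_iw_i(S_i)\notin[M,M]$ for all $w_i\in W$ and all proper Levi subgroups $M\supset T$. For generic $S$ the stack is smooth and Deligne–Mumford, and $E_{\rm st}$ is its usual stringy E-polynomial (Lemma 7.1). In general the age is half the virtual codimension of the fixed locus, and we take the formula above as the definition.

**Theorem A.** *The equality*
$$E_{\rm st}(\mathcal M_G(S))=E_{\rm st}(\mathcal M_{G^\vee}(S^\vee))$$
*holds in each of the following cases.*

1. *The tuples $S\in\prod Z(L_i)^\circ$ and $S^\vee\in\prod Z(L_i^\vee)^\circ$ are both generic.*
2. *All $S_i$ and $S_i^\vee$ equal $1$. For $n=0$ these are the stacks of all local systems on a closed surface of genus $g$.*

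With all $P_i=B$, case 1 covers every generic tuple of strongly regular semisimple classes. Generic tuples as in case 1 exist unless there are $M$ and $w_i$ as above with $w_iZ(L_i)^\circ\subset[M,M]$ for all $i$. This condition depends only on the reflection representation of $W$, so it is the same for $G$ and $G^\vee$. In particular such tuples exist whenever some $P_i=B$.

Theorem A follows from a more precise statement over finite fields. Take $G$ and $G^\vee$ split over $\mathbb F_q$, with Frobenius $F$. An element $S_i^\vee\in Z(L_i^\vee)^F$ defines a linear character $\eta_i$ of $L_i^F$, hence of $P_i^F$. Put

$$Z_G(S,S^\vee)=\frac1{|G^F|}\sum_{(s,r)\in I_G(S)(\mathbb F_q)}q^{\operatorname{age}(s,r)}\prod_i\eta_i(x_i^{-1}sx_i),$$

where the $x_i$ are chosen in $G^F$.

**Theorem B.** *There is a finitely generated ring $\mathcal O\subset\mathbb C$, depending only on $G$, with the following property. If there is a homomorphism $\mathcal O\to\mathbb F_q$, then for all $g,n,P_i$ and all $S_i\in Z(L_i)^F$, $S_i^\vee\in Z(L_i^\vee)^F$,*
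$$Z_G(S,S^\vee)=Z_{G^\vee}(S^\vee,S).$$

No genericity is assumed here. The exchange of monodromies with the twists $\eta_i$ is an arithmetic counterpart of the exchange of parameters predicted by Gukov and Witten [GW].

Our conclusions concern E-polynomials and point counts. We do not prove the motivic refinement in [dA], or an isomorphism of cohomology groups.

### 1.3. Method

Turaev [Tu, Theorem 3.6 and §4.11] shows that a semisimple two-dimensional theory with symmetry group $\pi$ is determined, up to scaling, by the $\pi$-orbits of its basic idempotents and a class in $H^2$ of each stabiliser. Its surface invariants are Verlinde sums over the idempotents. So two theories can be compared on all surfaces at once by comparing these data.

The count $Z_G$ is a Verlinde sum over pairs $(s,\chi)$ with $\chi\in\operatorname{Irr}C_G(s)^F$. The difficulty is that both $C_G(s)$ and the centre of its identity component may be disconnected. We treat the two kinds of disconnectedness as a single finite symmetry $\pi$ of a group with connected centre, using the algebras of [Tu, §10.1]. We prove that all the classes in $H^2$ vanish, and that the orbits and stabilisers have a description symmetric in $G$ and $G^\vee$.

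Computing E-polynomials of character varieties by character sums is due to Hausel and Rodriguez-Villegas [HRV]. In type A, [AM] uses Clifford theory for the twisted sectors. Complements in centralisers are studied in [DM2], and Jordan decomposition in disconnected settings in [ArM]. We prove the statements we need from the results quoted in §2.

## 2. Notation and quoted results

Let $k=\overline{\mathbb F}_q$ have characteristic $p\ge5$. We use standard Deligne–Lusztig theory as in [DL, GM]. For a connected reductive group $K$, write $N_K$ for its number of positive roots and $\varepsilon_K=(-1)^{\mathbb F_q\text{-rank}}$.

### 2.1. Tori

Fix an isomorphism $k^\times\cong\mathbb Z_{(p)}/\mathbb Z$. Let $T$ be a torus with cocharacter lattice $Y$ and character lattice $X$. Then $T=Y\otimes\mathbb Z_{(p)}/\mathbb Z$ and $T^\vee=X\otimes\mathbb Z_{(p)}/\mathbb Z$. Automorphisms of $Y$ act contragrediently on $X$.

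For an automorphism $w$ of finite order, put $T[w]=\{s\in T:w(s^q)=s\}$. If $s\in T[w]$ and $t\in T^\vee[w^{-1}]$ are represented by $y$ and $x$, set
$$\langle s,t\rangle_w=\exp\big(2\pi i\,\langle x,(qw-1)y\rangle\big).$$
This is the usual perfect pairing of dual finite tori. Since $\langle x,wy\rangle=\langle w^{-1}x,y\rangle$, we have
$$\langle s,t\rangle_w=\langle t,s\rangle_{w^{-1}}.\tag{1}$$

A *pinned group* $(K,F)$ is a connected reductive group over $\mathbb F_q$ with an $F$-stable pinning. Write $T$ for its torus, $\Psi$ for its roots and $W_K$ for its Weyl group. On $T$ we have $F(s)=\varphi(s^q)$ for an automorphism $\varphi$ of finite order.

Each $w\in W_K\varphi$ gives an $F$-stable maximal torus $T_w$ with $T_w^F\cong T[w]$. For $t\in T^\vee[w^{-1}]$ we use the signed Deligne–Lusztig character
$$R^K(w,t)=\varepsilon_K\varepsilon_{T_w}R_{T_w}^K\big(\langle-,t\rangle_w\big).$$

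### 2.2. Parameters

Let $\Psi$ be a root system and $\kappa$ a coset of $W(\Psi)$ acting on $\Psi$. Choose a base, and twist the split pinned adjoint group of type $\Psi$ by the element of $\kappa$ preserving that base. Let $\operatorname{Uch}(\Psi,\kappa)$ be the set of unipotent characters of the resulting finite group.

This set is canonically independent of the base. It is functorial for isomorphisms of pairs $(\Psi,\kappa)$, and $W(\Psi)$ acts trivially on it. For $\rho\in\operatorname{Uch}(\Psi,\kappa)$ and $w\in\kappa$, put $\mu(\rho,w)=\langle\rho,R(w,1)\rangle$. Unipotent characters and these multiplicities are the same for a connected reductive group and its adjoint quotient [DL, 7.10].

For a pinned group $K$ and $t\in T^\vee$, put $\Psi_t=\{\alpha\in\Psi:\alpha^\vee(t)=1\}$. Let $\mathcal Q(K)$ be the set of triples $(t,\kappa,\rho)$ with
$$\kappa=W(\Psi_t)w\subset W_K\varphi,\qquad t\in T^\vee[w^{-1}],\qquad\rho\in\operatorname{Uch}(\Psi_t,\kappa).$$
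Both $W_K$ and the pinned automorphisms commuting with $F$ act on $\mathcal Q(K)$. For a subset $O\subset\mathcal Q(K)$ put
$$\mu_O(w,t)=\sum_{\rho\,:\,(t,W(\Psi_t)w,\rho)\in O}\mu(\rho,w).$$

### 2.3. Results on characters

**(J) Equivariant Jordan decomposition** ([Lu1, 4.23], [DM1, Theorem 7.1], [CS, Theorem 3.1]). If $Z(K)$ is connected, there is a bijection $\chi\mapsto O_\chi$ from $\operatorname{Irr}K^F$ to $\mathcal Q(K)/W_K$ with
$$\langle\chi,R^K(w,t)\rangle=\mu_{O_\chi}(w,t).$$
It is equivariant for pinned automorphisms commuting with $F$. Tensoring with the linear character attached to a rational central element $z$ of the dual group corresponds to $(t,\kappa,\rho)\mapsto(zt,\kappa,\rho)$.

**(D) Duality of unipotent characters.** There are bijections $\rho\mapsto\rho^\vee$ from $\operatorname{Uch}(\Psi,\kappa)$ to $\operatorname{Uch}(\Psi^\vee,\kappa^{-1})$, natural in $(\Psi,\kappa)$, with $\mu(\rho^\vee,w^{-1})=\mu(\rho,w)$.

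In the cited sources, the third entry of a parameter is a unipotent character of the centraliser of $t$ in the dual group, that is, an element of $\operatorname{Uch}(\Psi_t^\vee,\kappa^{-1})$. Taking $K$ adjoint and $t=1$ gives a bijection as in (D), equivariant for the automorphisms of $(\Psi,\kappa)$. Choosing one pair in each isomorphism class makes it natural. We have used (D) to put (J) in the form above.

**(M) Multiplicity freeness** ([Lu2]; see [GM, §1.7]). If $Z(K)$ is connected, every irreducible character of $K^F$ restricts without multiplicities to $[K,K]^F$.

**(S) Späth's theorem** ([Sp, Theorem A], completing work of Cabanes and Späth). Let $D$ be the group of rational points of a pinned simple simply connected group, and let $\mathfrak E(D)$ be its group of graph and field automorphisms. The orbits of the diagonal automorphisms on $\operatorname{Irr}D$ have an $\mathfrak E(D)$-stable set of representatives, each member $\chi$ of which extends to $D\rtimes\mathfrak E(D)_\chi$.

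## 3. Centralisers are pinned semidirect products

Return to the semisimple group $G$. Write $\widetilde W=Y\rtimes W=W_{\rm aff}\rtimes\Omega$, acting on $V=Y\otimes\mathbb R$, where $\Omega$ is the stabiliser of the fundamental alcove.

Let $\tilde\alpha_i$ ($i\in\mathcal I$) be the affine simple roots, with gradients $\alpha_i\in\Phi$ and reflections $r_i$. The group $\Omega$ is abelian, permutes $\mathcal I$, and embeds in $W$. Let $e_i\in\mathfrak g_{\alpha_i}$ be Chevalley basis vectors.

**Lemma 3.1.** *Over $\mathbb C$, let $\widehat\Omega$ consist of the elements $\dot\omega\in N_G(T)$ that lift some $\omega\in\Omega$ and satisfy $\operatorname{Ad}(\dot\omega)e_i=e_{\omega(i)}$ for all $i\in\mathcal I$. Then $\widehat\Omega$ is an abelian extension of $\Omega$ by $Z(G)$.*

*Proof.* The kernel of $\widehat\Omega\to\Omega$ is $Z(G)$. Surjectivity can be checked in each simple factor of the adjoint group. Number its affine simple roots $0,\dots,l$, with $\sum m_i\alpha_i=0$ and $m_0=1$.

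By Kostant [Ko], $e=\sum e_i$ is regular semisimple, and some invariant polynomial $f$ of degree $\sum m_i$ has $f(e)\ne0$. Invariance under $T$ gives $f(\sum z_ie_i)=f(e)\prod z_i^{m_i}$.

Adjust a lift of $\omega$ by $T$ so that it sends $e_i$ to $e_{\omega(i)}$ for $i\ne0$. It then sends $e_0$ to $ze_{\omega(0)}$ for some $z$. Since $m_{\omega(0)}=1$, invariance of $f$ forces $z=1$. This proves surjectivity.

Finally, $\widehat\Omega$ centralises the regular semisimple element $\sum_{i\in\mathcal I}e_i$ of $\mathfrak g$, whose centraliser in $G$ is a torus. So $\widehat\Omega$ is abelian. ∎

Choose a finitely generated ring $\mathcal O\subset\mathbb C$ that contains a primitive $|W|$-th root of unity, and over which the elements of $\widehat\Omega$ are defined for both $G$ and $G^\vee$. Invert finitely many primes so that, for every $\mathcal O\to\mathbb F_q$ and for both groups:

* $p\ge5$ and $q\equiv1\pmod{|W|}$;
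* no quotient of $X$ by a lattice spanned by roots has $p$-torsion;
* $\widehat\Omega$ reduces to a subgroup of $G(\mathbb F_q)$ with the properties in Lemma 3.1.

Until §7 we work over such a field, and $F$ is the split Frobenius of $G$.

Let $n_i$ be the standard lift of the reflection in $\alpha_i$ determined by $e_i$ in the simply connected cover $G_{\rm sc}$. If $i\ne j$ and $r_ir_j$ has finite order, then $\alpha_i,\alpha_j$ form a base of a closed subsystem of rank two. So $n_i,n_j$ satisfy the braid relation [Spr, 9.3.2]. Reduced expressions therefore define elements $n(u)\in G_{\rm sc}^F$ for $u\in W_{\rm aff}$. We use the same notation for their images in $G$.

**Lemma 3.2.** *We have $\dot\omega\, n(u)\,\dot\omega^{-1}=n(\omega u\omega^{-1})$ for $\dot\omega\in\widehat\Omega$. If $u(\tilde\alpha_i)=\tilde\alpha_j$, then $\operatorname{Ad}(n(u))e_i=e_j$.*

*Proof.* The first claim holds because $\dot\omega$ conjugates $n_i$ to $n_{\omega(i)}$.

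For the second, $ur_i=r_ju$ has length $\ell(u)+1$, so $n(u)n_in(u)^{-1}=n_j$. If $\operatorname{Ad}(n(u))e_i=ze_j$, the left side equals $\alpha_j^\vee(z)n_j$. Coroots are injective in $G_{\rm sc}$, so $z=1$. ∎

For $s\in T$, let $\Phi_s=\{\alpha:\alpha(s)=1\}$ and let $W_s$ be the stabiliser of $s$ in $W$. By Lang's theorem, semisimple classes of $G^F$ correspond to $W$-orbits of pairs
$$(s,W(\Phi_s)w),\qquad s\in T[w].\tag{2}$$
Explicitly, take any lift $\dot w$ and write $\dot w=h^{-1}F(h)$. The class is that of $hsh^{-1}$, and $\operatorname{Ad}(h)$ carries the Frobenius $\operatorname{Ad}(\dot w)\circ F$ to $F$.

**Proposition 3.3.** *Every orbit (2) has a representative $(s,W(\Phi_s)\varphi)$ with the following properties. Put $H=C_G(s)$ and $K=H^\circ$. There are a lift $\dot\varphi$ and a subgroup $A\subset\Omega$, with preimage $\widehat A\subset\widehat\Omega$, such that, with $F'=\operatorname{Ad}(\dot\varphi)\circ F$:*

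1. *$W_s=W(\Phi_s)\rtimes A$;*
2. *$F'$ and $\widehat A$ preserve a common pinning of $K$ with torus $T$, and $F'$ fixes $\widehat A$ pointwise;*
3. *there is a bijection $\operatorname{Irr}H^{F'}\to\operatorname{Irr}(K^{F'}\rtimes A)$ that preserves restriction to $K^{F'}$.*

*Proof.* After conjugating by $W$, we may represent $s$ by a point $y$ of the closed fundamental alcove. Put $J=\{j:\tilde\alpha_j(y)=0\}$ and $A=\Omega_y$. Then $\{\alpha_j\}_{j\in J}$ is a base of $\Phi_s$. The stabiliser $\widetilde W_y=\langle r_j:j\in J\rangle\rtimes A$ maps isomorphically onto $W_s$. This gives (1).

Let $\varphi$ be the element of the coset that preserves this base. Since $\varphi(s^q)=s$ and $W_{s^q}=W_s$, it normalises $W_s$. Let $\Pi=y+V^{W_s}$ be the fixed space of $\widetilde W_y$.

*We claim that $\varphi$ has a lift $\tilde\varphi\in\widetilde W$ preserving $\Pi$.* The barycentre $y_0$ of the orbit $\widetilde W_y\cdot0$ lies in $\Pi\cap|W|^{-1}Y$. Hence $y_1=(q-1)y_0$ lies in $Y$, and
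$$qy=y+(q-1)(y-y_0)+y_1\in\Pi+y_1.$$
Also $\varphi(qy)=y+y_2$ for some $y_2\in Y$. Thus $\varphi(\Pi+y_1)=\Pi+y_2$, and $\tilde\varphi(v)=\varphi(v+y_1)-y_2$ is the required lift.

The pointwise stabiliser of $\Pi$ is $\widetilde W_y$, so $\tilde\varphi$ normalises $\widetilde W_y$. It also permutes the affine roots vanishing on $\Pi$, which are identified with $\Phi_s$ by their gradients. Hence it permutes $\{\tilde\alpha_j\}_{j\in J}$. It therefore normalises $A$, which is the stabiliser of this set in $\widetilde W_y$. Since $A$ embeds in the abelian quotient $\widetilde W/W_{\rm aff}$, the element $\tilde\varphi$ centralises $A$.

Write $\tilde\varphi=\omega u$ with $\omega\in\Omega$ and $u\in W_{\rm aff}$. Then $u$ centralises $A$ and sends each $\tilde\alpha_j$ ($j\in J$) to an affine simple root. Put $\dot\varphi=\dot\omega\,n(u)$. By Lemmas 3.1 and 3.2, $\dot\varphi$ centralises $\widehat A$ and permutes $\{e_j\}_{j\in J}$. The group $\widehat A$ also permutes this set, and $F$ fixes $\widehat A$ and the $e_j$. This proves (2).

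It follows that $H^{F'}=K^{F'}\widehat A$ and $K^{F'}\cap\widehat A=Z(G)$. For each character $\zeta$ of $Z(G)$, choose an extension $\hat\zeta$ to the abelian group $\widehat A$. Let $\sigma$ be a representation of $H^{F'}$ on which $Z(G)$ acts by $\zeta$. Then
$$(x,a)\longmapsto\sigma(x\dot a)\,\hat\zeta(\dot a)^{-1}$$
is a representation of $K^{F'}\rtimes A$, independent of the lift $\dot a\in\widehat A$. Since $Z(G)$ is central in both groups, this construction is invertible for each $\zeta$. This proves (3). ∎

## 4. Stabilisers and cocycles

Let a finite group $\pi$ act on a semisimple complex algebra $\mathcal B$. The crossed product $\mathcal B\rtimes\pi$ is a biangular $\pi$-algebra in the sense of [Tu, §10.1]. The basic idempotents of its field theory correspond to the simple $\mathcal B$-modules $\mathcal V$. Each stabiliser $\pi_{\mathcal V}$ acts projectively on $\mathcal V$, which defines a class in $H^2(\pi_{\mathcal V},\mathbb C^\times)$.

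We use these data through the following standard fact of Clifford theory. If all the classes vanish, the simple $\mathcal B\rtimes\pi$-modules are
$$\operatorname{Ind}_{\mathcal B\rtimes\pi_{\mathcal V}}^{\mathcal B\rtimes\pi}(\mathcal V\otimes\tau),\tag{3}$$
where $\mathcal V$ runs over orbit representatives and $\tau\in\operatorname{Irr}\pi_{\mathcal V}$.

Let $(K,F)$ be a pinned group such that $X/\mathbb Z\Psi$ has no $p$-torsion. Let a finite group $A$ act on it by pinned automorphisms commuting with $F$. For each orbit $O$ of $W_K\rtimes A$ on $\mathcal Q(K)$, choose $(t,\kappa,\rho)\in O$ and put
$$\Gamma_O=\operatorname{Stab}_{W_K\rtimes A}(t,\kappa,\rho)/W(\Psi_t).$$

**Proposition 4.1.** *The irreducible characters $\chi$ of $K^F\rtimes A$ are in bijection with pairs $(O,\tau)$, $\tau\in\operatorname{Irr}\Gamma_O$, in such a way that*
$$\langle\chi|_{K^F},R^K(w,t)\rangle=\dim\tau\cdot\mu_O(w,t).$$

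*Proof.* **Step 1: the symmetry group.** Put $\widetilde K=(K\times T)/\{(z,z^{-1}):z\in Z(K)\}$. This is a pinned group with connected centre. It contains $K$, has the same derived group, and carries actions of $F$ and $A$. Set
$$\Lambda=\operatorname{Irr}(\widetilde K^F/K^F),\qquad\pi=\Lambda\rtimes A,\qquad\mathcal B=\mathbb C[\widetilde K^F],$$
where $\lambda\in\Lambda$ acts on $\mathcal B$ by $x\mapsto\lambda(x)x$.

Decomposing under $\Lambda$ shows that a $\mathcal B\rtimes\pi$-module is the same as a representation of $\widetilde K^F\rtimes A$ with a compatible grading by $\widetilde K^F/K^F$. Taking the part of neutral degree is an equivalence with representations of $K^F\rtimes A$; its inverse is induction. The module corresponding to $\chi$ restricts to $\mathcal B$ as $\operatorname{Ind}_{K^F}^{\widetilde K^F}(\chi|_{K^F})$.

**Step 2: the cocycles vanish.** Let $K_{\rm sc}$ be the simply connected cover of $[K,K]$. Then $K_{\rm sc}^F=\prod_jD_j^{m_j}$, with $D_j$ as in (S), and $A$ acts through $\prod_j\mathfrak E(D_j)\wr\mathfrak S_{m_j}$.

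Let $\mathbb T$ be the product of the sets of representatives given by (S). It is an $A$-stable set of representatives for the diagonal orbits on $\operatorname{Irr}K_{\rm sc}^F$.

Each $\psi\in\mathbb T$ extends to $K_{\rm sc}^F\rtimes A_\psi$. To see this, conjugate in the wreath product so that factors of $\psi$ in the same $\mathfrak E(D_j)$-orbit are equal. The stabiliser is then a product of groups $\mathfrak E(D_j)_\nu\wr\mathfrak S_m$. Tensor powers of the extensions given by (S), with $\mathfrak S_m$ permuting the factors, provide an extension of $\psi$.

Let $\mathcal V$ be a simple $\mathcal B$-module. Its pullback to $K_{\rm sc}^F$ is multiplicity free. Indeed, choose a central extension of $\widetilde K$ by a torus, defined over $\mathbb F_q$, with derived group $K_{\rm sc}$. This extension has connected centre, and its rational points surject onto $\widetilde K^F$, so (M) applies.

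The constituents of the pullback form one full diagonal orbit, because $\widetilde K^F\to K_{\rm ad}^F$ is onto. Let $\mathcal V_0\subset\mathcal V$ be the constituent whose character $\psi$ lies in $\mathbb T$. Fix an extension $\sigma$ of $\mathcal V_0$ to $K_{\rm sc}^F\rtimes A_\psi$.

For $\gamma=(\lambda,a)\in\pi_{\mathcal V}$, choose an operator $\Theta_\gamma$ on $\mathcal V$ implementing the automorphism $\gamma$ of $\mathcal B$. Since $\lambda$ is trivial on the image of $K_{\rm sc}^F$, the operator $\Theta_\gamma$ sends $\mathcal V_0$ to a constituent with character ${}^a\psi$. This character lies in $\mathbb T$ and in the diagonal orbit of $\psi$, so it equals $\psi$.

Thus $\Theta_\gamma$ preserves $\mathcal V_0$. By Schur's lemma it can be rescaled to agree with $\sigma(a)$ on $\mathcal V_0$. Now $\Theta_\gamma\Theta_{\gamma'}$ and $\Theta_{\gamma\gamma'}$ are proportional and agree on $\mathcal V_0$, so they are equal. Hence the class in $H^2(\pi_{\mathcal V},\mathbb C^\times)$ vanishes.

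**Step 3: orbits and stabilisers.** The map of dual tori $\widetilde T^\vee\to T^\vee$ is onto. Its kernel is the central torus dual to $\widetilde K/K$, whose group of rational points is $\Lambda$. By Lang's theorem, $\mathcal Q(\widetilde K)\to\mathcal Q(K)$ is onto, and $\Lambda$ acts simply transitively on its fibres. By (J),
$$(\operatorname{Irr}\widetilde K^F)/\pi=\mathcal Q(\widetilde K)\big/\big(\Lambda\rtimes(W_K\rtimes A)\big)=\mathcal Q(K)/(W_K\rtimes A).$$

Let $\mathcal V$ have parameter $(\tilde t,\kappa,\rho)$, lying over $(t,\kappa,\rho)\in O$. The stabiliser of $(\tilde t,\kappa,\rho)$ in $\Lambda\rtimes(W_K\rtimes A)$ maps isomorphically onto the stabiliser of $(t,\kappa,\rho)$ in $W_K\rtimes A$. It also maps onto $\pi_{\mathcal V}$, with kernel the stabiliser in $W_K$. Since $Z(\widetilde K)$ is connected, Steinberg's connectedness theorem shows that this kernel is $W(\Psi_t)$. Hence $\pi_{\mathcal V}\cong\Gamma_O$, and (3) gives the bijection.

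**Step 4: multiplicities.** Given $(w,t)$, lift $t$ to $\tilde t\in\widetilde T^\vee[w^{-1}]$. Then $R^{\widetilde K}(w,\tilde t)$ restricts to $R^K(w,t)$. By Frobenius reciprocity, Step 1 and (3),
$$\langle\chi|_{K^F},R^K(w,t)\rangle=\dim\tau\sum_{\mathcal V'\in\pi\cdot\mathcal V}\langle\mathcal V',R^{\widetilde K}(w,\tilde t)\rangle.$$
The parameter orbits of the modules $\mathcal V'$ partition the preimage of $O$. By (J), the sum equals $\mu_O(w,t)$. ∎

## 5. The duality

Let $\mathcal S(G)$ be the set of $G^F$-conjugacy classes of pairs $(s,\chi)$, with $s\in G^F$ semisimple and $\chi\in\operatorname{Irr}C_G(s)^F$.

Let $T'$ be an $F$-stable maximal torus, $s'\in T'^F$ and $\theta\in\operatorname{Irr}T'^F$. If $\xi\in\mathcal S(G)$ has a representative $(s',\chi')$, put
$$m_\xi(T',s',\theta)=\varepsilon_{K'}\varepsilon_{T'}\big\langle\chi'|_{K'^F},R_{T'}^{K'}\theta\big\rangle,\qquad K'=C_G(s')^\circ.$$
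Otherwise put $m_\xi(T',s',\theta)=0$.

For $w\in W$, $s\in T[w]$ and $t\in T^\vee[w^{-1}]$, write $m_\xi(w,s,t)$ for the value at $(T_w,s,\langle-,t\rangle_w)$. This function is invariant under the simultaneous action of $W$ on $(w,s,t)$.

**Theorem 5.1.** *There is a bijection $\mathcal S(G)\to\mathcal S(G^\vee)$, $\xi\mapsto\xi^\vee$, such that*
$$m_\xi(w,s,t)=m_{\xi^\vee}(w^{-1},t,s)\qquad\text{for all }w,s,t.$$

*Proof.* For $(s,t)\in T\times T^\vee$ put
$$\Phi_{s,t}=\{\alpha\in\Phi:\alpha(s)=1,\ \alpha^\vee(t)=1\}.$$
Let $\mathcal P(G)$ be the set of quadruples $(s,t,\kappa,\rho)$ with
$$\kappa=W(\Phi_{s,t})w\subset W,\qquad s\in T[w],\qquad t\in T^\vee[w^{-1}],\qquad\rho\in\operatorname{Uch}(\Phi_{s,t},\kappa).$$
For a $W$-orbit $O\subset\mathcal P(G)$, let $\Gamma_O$ be the stabiliser in $W$ of one of its points, modulo $W(\Phi_{s,t})$.

The set $\mathcal P(G)$ maps equivariantly to the set of pairs (2). Take a representative $(s,W(\Phi_s)\varphi)$ as in Proposition 3.3. The fibre over it is $\mathcal Q(K)$ for the pinned group $(K,F')$. Its stabiliser is $W_s=W_K\rtimes A$, because $A$ commutes with $\varphi$.

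Propositions 3.3 and 4.1 therefore identify $\mathcal S(G)$ with the set of pairs $(O,\tau)$, where $O\in\mathcal P(G)/W$ and $\tau\in\operatorname{Irr}\Gamma_O$. Under this identification,
$$m_{(O,\tau)}(w,s,t)=\dim\tau\sum_{\rho\,:\,(s,t,W(\Phi_{s,t})w,\rho)\in O}\mu(\rho,w).\tag{4}$$
Indeed, those propositions give (4) over the chosen representative. Both sides are $W$-invariant, and both vanish over the other semisimple classes.

By (D), the map
$$(s,t,\kappa,\rho)\longmapsto(t,s,\kappa^{-1},\rho^\vee)$$
is a $W$-equivariant bijection $\mathcal P(G)\to\mathcal P(G^\vee)$. It identifies the orbits and the groups $\Gamma_O$. It carries the right side of (4) to the same expression for $G^\vee$ at $(w^{-1},t,s)$. ∎

## 6. The Verlinde formula and the proof of Theorem B

Let $L$ be a standard Levi subgroup, $S\in Z(L)^F$ and $S^\vee\in Z(L^\vee)^F$. The linear character $\eta$ attached to $S^\vee$ depends multiplicatively on $S^\vee$, and restricts to $\langle-,S^\vee\rangle_w$ on $T_w^F$ for $w\in W_L$. Define
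$$\beta_\xi(L,S,S^\vee)=\frac{q^{-N_L}}{|W_L|}\sum_{w\in W_L}\frac1{|T[w]|}\sum_{\substack{s\in T[w]\\ t\in T^\vee[w^{-1}]}}\langle s,S^\vee\rangle_w\,\langle S,t\rangle_w\;m_\xi(w,s,t).$$

We have $|T[w]|=|T^\vee[w^{-1}]|$. So (1) and Theorem 5.1 give
$$\beta_\xi(L,S,S^\vee)=\beta_{\xi^\vee}(L^\vee,S^\vee,S).\tag{5}$$

**Proposition 6.1.** *The numbers $\beta_\xi(G,1,1)$ are positive, and*
$$Z_G(S,S^\vee)=\sum_{\xi\in\mathcal S(G)}\beta_\xi(G,1,1)^{2-2g-n}\prod_{i=1}^n\beta_\xi(L_i,S_i,S_i^\vee).$$

Together with (5), this proves Theorem B.

*Proof.* Fix a semisimple element $s\in G^F$, and put $H=C_G(s)$ and $K=H^\circ$. For each puncture define a class function on $H^F$ by
$$f_i(c)=\sum_{xP_i^F}\eta_i(x^{-1}sx)\,q^{\dim U_i-\dim C_{U_i}(x^{-1}sx)}.$$
The sum is over the cosets in $G^F/P_i^F$ with $x^{-1}sx\in P_i$ and $x^{-1}cx\in S_iU_i$. Write $\chi(f)=\sum_cf(c)\chi(c)$.

Frobenius' formula for the finite group $H^F$ reads
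$$\sum_{\prod[a_j,b_j]\prod c_i=1}\ \prod_if_i(c_i)=|H^F|^{2g-1}\sum_{\chi\in\operatorname{Irr}H^F}\chi(1)^{2-2g}\prod_i\frac{\chi(f_i)}{\chi(1)}.$$
The remaining part of the age is $(2g-2)(N_G-N_K)$. For $\xi=(s,\chi)$ put
$$\delta_\xi=q^{N_G-N_K}|H^F|/\chi(1).$$
Summing over the classes of $s$ gives
$$Z_G(S,S^\vee)=\sum_\xi\delta_\xi^{2g-2}\prod_i\frac{\chi(f_i)}{\chi(1)}.\tag{6}$$

We now drop the index $i$ and prove
$$\chi(f)/\chi(1)=\delta_\xi\,\beta_\xi(L,S,S^\vee).\tag{7}$$

A semisimple element of $P^F$ is $U^F$-conjugate to an element of $L^F$. So every coset in the definition of $f$ contains an $x$ with $s'=x^{-1}sx\in L^F$. It contains exactly $|L^F||U'^F|$ such elements, where $U'=C_U(s')$.

Put $K'=C_G(s')^\circ$ and $M=C_L(s')^\circ$. Then $MU'$ is an $F$-stable parabolic subgroup of $K'$, and $S\in Z(M)$. The elements of $SU$ that commute with $s'$ are those of $SU'$.

Let $\chi'$ be the transport of $\chi$ to $C_G(s')^F$. Let $\psi_{s'}$ be the Harish-Chandra restriction of $\chi'|_{K'^F}$ to $M^F$, so that $\sum_{u\in U'^F}\chi'(Su)=|U'^F|\,\psi_{s'}(S)$. Each $s'$ arises from $|H^F|$ elements $x$. Hence
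$$\chi(f)=\frac{|H^F||U^F|}{|L^F|}\sum_{s'}\frac{\eta(s')\,\psi_{s'}(S)}{|U'^F|},\tag{8}$$
where $s'$ runs over the $G^F$-conjugates of $s$ that lie in $L^F$.

The regular character of $M^F$ is $q^{-N_M}\sum_{(T',\theta)}\varepsilon_M\varepsilon_{T'}R_{T'}^M\theta$ [DL, §7]. Here $T'$ runs over all $F$-stable maximal tori of $M$, and $\theta\in\operatorname{Irr}T'^F$. The central element $S$ acts on $R_{T'}^M\theta$ by $\theta(S)$. Using adjunction, transitivity of induction and $\varepsilon_M=\varepsilon_{K'}$, we obtain
$$\psi_{s'}(S)=q^{-N_M}\sum_{(T',\theta)}\theta(S)\,m_\xi(T',s',\theta).$$

The maximal tori of $M$ are the maximal tori of $L$ that contain $s'$. Moreover $|U'^F|q^{N_M}=q^{N_K}$ and $|U^F|=q^{N_G-N_L}$. So (8) becomes
$$\frac{\chi(f)}{\chi(1)}=\delta_\xi\,\frac{q^{-N_L}}{|L^F|}\sum_{T'\subset L}\ \sum_{s'\in T'^F}\ \sum_{\theta\in\operatorname{Irr}T'^F}\eta(s')\,\theta(S)\,m_\xi(T',s',\theta).$$
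For any conjugation-invariant function $h$ on the $F$-stable maximal tori of $L$,
$$\frac1{|L^F|}\sum_{T'}h(T')=\frac1{|W_L|}\sum_{w\in W_L}\frac{h(T_w)}{|T[w]|}.$$
This proves (7).

Finally take $P=G$ and $S=S^\vee=1$. Then $f$ is the delta function at $1$, so (7) gives $\beta_\xi(G,1,1)=\delta_\xi^{-1}$. Substituting this and (7) into (6) completes the proof. ∎

**Example.** By (5), the multisets $\{|G^F|/\delta_\xi\}$ agree for dual groups. For $\mathrm{SL}_2$ and $\mathrm{PGL}_2$ this can be checked from the character tables. Both groups give:

| value | $1$ | $q$ | $q+1$ | $q-1$ | $\frac{q+1}2$ | $\frac{q-1}2$ |
|---|---|---|---|---|---|---|
| multiplicity | $2$ | $2$ | $\frac{(q-3)(q+1)}2$ | $\frac{(q-1)(q+3)}2$ | $4$ | $4$ |

For $\mathrm{SL}_2$, the last two columns come from the characters of degree $(q\pm1)/2$, with $s$ central. For $\mathrm{PGL}_2$, they come from the linear characters of the dihedral centralisers of involutions.

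## 7. Proof of Theorem A

We return to the complex numbers. The following lemma is standard; compare [GKNW, §3].

**Lemma 7.1.** *If $S$ is generic, then $G$ acts on $\mathcal R_G(S)$ with finite stabilisers. The stack $\mathcal M_G(S)$ is smooth, and $E_{\rm st}(\mathcal M_G(S))$ is its usual stringy E-polynomial.*

*Proof.* Let $\Delta$ be the group generated by the $a_j,b_j,c_i$ at a point $r$. Suppose that $\Delta$ lies in a proper parabolic subgroup $Q$. After conjugation, $Q$ has a Levi subgroup $M\supset T$. The semisimple part of $c_i$ is $Q$-conjugate to some $w_i(S_i)$. Projecting the defining relation to $M/[M,M]$ contradicts genericity.

So $\Delta$ lies in no proper parabolic subgroup. Its Zariski closure is therefore reductive, and its centraliser is reductive and contains no nontrivial torus. Hence the centraliser is finite.

Consider the product map $\prod[a_j,b_j]\prod c_i$. Varying the $a_j,b_j$ and conjugating the individual pairs $(c_i,x_iP_i)$ shows that the image of its differential contains $(\mathfrak g^\Delta)^\perp=\mathfrak g$. Thus $\mathcal R_G(S)$ is smooth, and $[I_G(S)/G]$ is the whole inertia stack.

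Let $s$ fix $r$, and put $\mathfrak u_i=\operatorname{Lie}(x_iU_ix_i^{-1})$. In the representation ring of $\langle s\rangle$, the tangent space of the stack at $r$ has class
$$(2g-2)[\mathfrak g]+\sum_i\big([\mathfrak u_i]+[\mathfrak u_i^*]\big).$$
This representation is self-dual. So the fermionic shift of $s$ is half the codimension of its fixed space, which is $\operatorname{age}(s,r)$. Finally, $E([I_a/G])=E(I_a)/E(G)$ because $G$ is connected. ∎

We use Katz's theorem [HRV, Appendix, Theorem 6.1.2]. It says that if two separated schemes of finite type over a finitely generated ring $\mathcal O'\subset\mathbb C$ have the same number of points for every homomorphism from $\mathcal O'$ to a finite field, then their complex fibres have the same E-polynomial.

Enlarge $\mathcal O$ to a finitely generated ring $\mathcal O'$ over which $S$ and $S^\vee$ are defined. The semisimple locus is the image of the conjugation map $G\times T\to G$, and dimensions of centralisers are constructible functions. So each $I_a$ spreads out to a constructible set over $\mathcal O'$, whose geometric fibres have the same description as over $\mathbb C$. Decompose these sets into locally closed pieces.

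Since $|G^F|=|G^{\vee F}|$ and $E(G)=E(G^\vee)$, Katz's theorem reduces Theorem A to the identity
$$Z_G(S,1)=Z_{G^\vee}(S^\vee,1)\qquad\text{for all }\mathcal O'\to\mathbb F_q,\tag{9}$$
where we may enlarge $\mathcal O'$ further. Precisely, we apply it to $\bigsqcup_aI_a\times\mathbb A^{a+a_0}$ and its analogue for $G^\vee$, with $a_0$ large.

In case 2, (9) is Theorem B with $S=S^\vee=1$.

In case 1, the stabilisers form a quasi-finite group scheme of finite type, by Lemma 7.1. Their orders are therefore bounded. Choose $m\ge1$ such that $s^m=1$ on both $I_G(S)$ and $I_{G^\vee}(S^\vee)$ over $\mathbb C$. The loci where $s^m\ne1$ are constructible over $\mathcal O'$ and have empty generic fibre. They become empty after localising $\mathcal O'$.

The groups $Z(L_i)^\circ$ and $Z(L_i^\vee)^\circ$ are tori. So we can enlarge $\mathcal O'$ until each $S_i$ and each $S_i^\vee$ is the $m$-th power of an $\mathcal O'$-point of the corresponding torus. For every $\mathcal O'\to\mathbb F_q$, the linear characters attached to $S_i^\vee$ and $S_i$ are then $m$-th powers of linear characters. They take the value $1$ on every element occurring in the sums that define $Z_G$ and $Z_{G^\vee}$. Hence
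$$Z_G(S,1)=Z_G(S,S^\vee)=Z_{G^\vee}(S^\vee,S)=Z_{G^\vee}(S^\vee,1),$$
where the middle equality is Theorem B. This proves (9), and with it Theorem A. ∎

As a consequence, solvability of the generic Deligne–Simpson problem is invariant under Langlands duality in the following sense.

**Corollary 7.2.** *In case 1 of Theorem A, $\mathcal M_G(S)$ is nonempty if and only if $\mathcal M_{G^\vee}(S^\vee)$ is nonempty.*

*Proof.* A nonempty $\mathcal M_G(S)$ has pure dimension $d=(2g-2)\dim G+2\sum\dim U_i$. A component of its inertia stack of age $a$ has dimension $d-2a$. So the coefficient of $(uv)^d$ in $E_{\rm st}$ is the number of components of age $0$, which is positive. The same holds for $G^\vee$, and Theorem A applies. ∎
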